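# Anderson Localization for Arbitrarily Many Interacting Quasi-Periodic Particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Anderson localization at strong disorder for $N$ interacting particles in a generic analytic quasi-periodic potential on $\mathbb Z^D$, for *arbitrary* $N$ and $D$. This follows from a theorem on quasi-periodic operators whose frequency matrix may depend on a *single* parameter. The theorem also covers moiré potentials.

**Table of Contents**

1. Introduction to the Theorem
2. Green's function estimates in $(\theta_1,\dots,\theta_\nu,E)$
3. Spectral analysis – proof of the Theorem

## 1. Introduction to the Theorem

Consider $N\ge2$ interacting particles on $\mathbb Z^D$, with Hamiltonian

$$H_N=\varepsilon\Delta+\sum_{i=1}^N v(\theta_i+\omega\cdot n_i)+\sum_{i<j}u(n_i-n_j)\quad\text{on }\ell^2(\mathbb Z^{ND}).\tag{1.1}$$

Here $\Delta$ is the nearest neighbor hopping operator, $v$ is real analytic and non-constant on $\mathbb T=\mathbb R/\mathbb Z$, and $\omega\in[0,1]^D$. The interaction is real, with $|u(n)|\le Ce^{-|n|^\alpha}$ for some $\alpha>0$. Identical particles correspond to $\theta_1=\dots=\theta_N$.

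All the particles share one frequency. When $D=1$, a single parameter therefore drives $N$ phases. We treat (1.1) as a case of

$$H=\varepsilon\Delta+V(\theta+A(\omega)n)+U(n)\quad\text{on }\ell^2(\mathbb Z^d),\tag{1.2}$$

where $V$ is real analytic on $\mathbb T^\nu$, $\omega$ lies in a closed cube $\Omega\subset\mathbb R^m$, and the $\nu\times d$ matrix $A$ is real analytic near $\Omega$. On lattices, $|n|$ denotes the sup norm. Fix a compact energy interval $I$ of positive length, and assume the following.

**(S)** There is $c>0$ such that $\max_j|\partial_{\omega_j}A(\omega)n|\ge c|n|$ for all $\omega\in\Omega$ and $n\in\mathbb Z^d$.

Let $\mathcal E$ be the closure of the set of unit vectors parallel to the non-zero vectors $\partial_{\omega_j}A(\omega)n$.

**(U)** $U$ takes values in a compact set $\mathcal U\subset\mathbb R$. For each $L\ge1$, the translates $U(n+\cdot)$ can be divided into at most $C_UL^{C_U}$ classes, so that two members of a class differ by at most $e^{-L}$ on $[-L,L]^d$. We call these the $L$-classes.

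**(N)** If $\theta\in\mathbb T^\nu$, $\mathbf e\in\mathcal E$, $u_0\in\mathcal U$ and $E\in I$, then $t\mapsto V(\theta+t\mathbf e)+u_0-E$ is not identically zero.

We prove the following.

**Theorem.** *Assume (S), (U) and (N), and let $\delta>0$. There is $\varepsilon_0>0$, depending on $U$ only through $\mathcal U$ and $C_U$, such that for $|\varepsilon|\le\varepsilon_0$ there is a set $\Omega'\subset\Omega$, with*

$$\operatorname{meas}(\Omega\setminus\Omega')\le\delta,$$

*having the following property. For every $\theta\in\mathbb T^\nu$ and almost every $\omega\in\Omega'$, the spectrum of $H$ in $I$ is pure point, and the corresponding eigenfunctions satisfy $|\psi(n)|\le C_\psi e^{-|n|}$.*

When this conclusion holds, we say that $H$ is *localized in $I$*. Let $\bar v$ be the mean of $v$.

**Corollary 1.** *Let $N\ge2$ and $D\ge1$ be arbitrary.*

(i) *There is a non-zero polynomial $P_N$ in the real and imaginary parts of the Fourier coefficients $\hat v(k)$, $1\le k\le N(N+1)$, such that if $P_N\ne0$, then $H_N$ is localized on its whole spectrum. The same holds if*

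$$\max v-\bar v>(N-1)(\bar v-\min v).\tag{1.3}$$

(ii) *For every $v$, $H_N$ is localized in any compact interval disjoint from*

$$[\,2\bar v+(N-2)\min v,\ 2\bar v+(N-2)\max v\,]+\mathcal U,$$

*where $\mathcal U$ is the closure of the set of values of the total interaction.*

**Corollary 2.** *Let $A(\omega)$ be the rotation of $\mathbb R^2$ by the twist angle $\omega$, and let $U=0$. Then $H$ is localized in any compact interval containing no $E$ such that $V\equiv E$ on a line. For $V=\cos2\pi\theta_1+\cos2\pi\theta_2$, only $E=0$ is excluded.*

*Remark.* Condition (1.3) holds for $v(x)=(1-r\cos2\pi x)^{-1}$ when $0<r<1$ and $(1+r)/(1-r)\ge N^2$. By the uniformity in $U$, part (i) includes $\Delta+\lambda\sum v+\sum u$ with fixed $u$ and large $\lambda$. For the cosine potential, the energies excluded in (ii) remain open. The threshold $\varepsilon_0$ depends on $N$, so nothing is asserted at positive particle density.

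### 1.1. Some background

For one particle on $\mathbb Z$ and general analytic potentials, localization is due to Bourgain and Goldstein [BG]. It was extended to $\mathbb Z^2$ by Bourgain, Goldstein and Schlag [BGS], to $\mathbb Z^d$ by Bourgain [B], and to any number of frequencies by Jitomirskaya, Liu and Shi [JLS]. In these works each component of the phase has its own frequency parameter, which is not the case in (1.1).

For random potentials, localization of any fixed number of interacting particles was proved by Chulaevsky and Suhov [CS] and by Aizenman and Warzel [AW]. For quasi-periodic potentials, Mastropietro [M] treated ground state correlations of weakly interacting fermions.

The closest result to ours is that of Bourgain and Kachkovskiy [BK], who settled the case $N=2$, $D=1$. They obtain localization on the whole spectrum if $v$ has no cosine-type symmetry, and away from finitely many energies otherwise. Conditions (U) and (N) are modeled on theirs. Their proof rests on an arithmetic, sublinear bound for the number of orbit points near a curve in $\mathbb T^2$. For $N\ge3$ the curve becomes a hypersurface, and we know of no such bound.

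To our knowledge, Corollary 1 is the first localization theorem for three or more interacting particles in a fixed analytic quasi-periodic potential. Corollary 2 concerns a lattice model of the localization observed in moiré structures [WZ].

### 1.2. Ideas of the proof

The plan comes from sect. 2 of Wang's construction of space quasi-periodic standing waves [W], which builds on [B]. The frequencies are the parameters. Green's functions are estimated in a multidimensional phase, and covariance carries the estimates to the lattice sites. The starting phase is then eliminated, using sites on well separated scales that depend *steeply* on the frequencies. It is remarked in [W] that, for the action considered there, steepness in half of the directions suffices. We show that *one* direction suffices.

With one direction, the resonant hypersurface may be almost tangent to the motion, and the algebraic elimination lemmas of [B, W] do not apply. We combine two facts instead. First, resonances lie in sublevel sets of local holomorphic determinants, so Cartan's estimate controls them along any steep *analytic* curve. Second, the Binyamini–Novikov version of the Yomdin–Gromov theorem [BN] covers an algebraic set, up to an error $e^{-L}$, by only $L^C$ analytic charts. Each new resonant site then lowers the dimension of the charts by one, and $\nu+2$ sites eliminate the phase and the energy.

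The use of Cartan's estimate in multiscale analysis goes back to [BGS]. We work with one-sided approximate inverses, in the spirit of Berti and Bolle [BB].

## 2. Green's function estimates in $(\theta_1,\dots,\theta_\nu,E)$

Below, $C$ and $c$ denote positive constants depending only on $\Omega,A,V,I,\mathcal U$ and $C_U$, and meas is outer Lebesgue measure.

### 2.1. Regular and singular points

Let $\mathcal X=\mathbb R^\nu\times I$, and write

$$x=(\theta,E),\qquad z=(\omega,x),\qquad z^{(n)}=(\omega,\theta+A(\omega)n,E).$$

For a translate $W$ of $U$, set

$$T(z,W)=\varepsilon\Delta+V(\theta+A(\omega)n)+W(n)-E.$$

With $(S_nh)(k)=h(k-n)$, the covariance reads

$$T(z,W)S_n=S_nT(z^{(n)},W(n+\cdot)).\tag{2.1}$$

For $K\ge4$, define

$$\|h\|_K=\sum_n|h(n)|\,e^{(1+1/\log K)|n|}.$$

**Definition.** A real point $z$ is *$K$-regular for $W$* if there is a real $h$, supported in $[-K,K]^d$, with

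$$\|h\|_K\le e^K,\qquad\|T(z,W)h-\delta_0\|_K\le1/10.\tag{2.2}$$

It is *$K$-regular* if this holds for every $W$, and *$K$-singular* otherwise.

Thus $h$ is an approximate column of the Green's function. A $K$-regular point is $L$-regular for all $L\ge K$.

### 2.2. Analytic and semi-algebraic tools

The first tool is Cartan's estimate; see [L, Lecture 11].

**Lemma 2.1.** *Let $g$ be holomorphic on $|t|<4$, with $|g|\le e^X$, $X\ge1$. Suppose that $|g(t_*)|\ge e^{-X}$ for some $t_*\in[-1,1]$. Then for $Y>0$,*

$$\operatorname{meas}\{t\in[-1,1]:|g(t)|\le e^{-Y}\}\le Ce^{-cY/X}.$$

The second is Theorem 1 of [BN]. The polynomial dependence on $r$ is essential for us.

**Lemma 2.2.** *Let $\mathcal Y\subset[0,1]^\mu$ be a semi-algebraic set of dimension $k$, defined by polynomials whose degrees add up to $\beta$. For each $r\ge1$, $\mathcal Y$ is covered by the images of at most $C\beta^Cr^k$ maps $\varphi:(0,1)^k\to\mathcal Y$ of class $C^r$, with $|\partial^\alpha\varphi|\le\alpha!$ for $|\alpha|\le r$. Here $C=C(\mu)$.*

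The third is Yomdin's quantitative Sard theorem; see [YC, Chap. 7].

**Lemma 2.3.** *Let $g:\mathbb R^\mu\to\mathbb R^m$, $\mu\ge m$, be a polynomial map of degree at most $B$, with $\|dg\|\le1$ on $[-1,1]^\mu$. Let $0<\gamma<1$, and let $\Sigma$ be the set of points of the cube at which the $m$-th singular value of $dg$ is at most $\gamma$. Then the $\gamma$-neighborhood of $g(\Sigma)$ has measure at most $CB^C\gamma$, with $C=C(\mu)$.*

We recall why the dependence on $B$ is polynomial. The lexicographically first points of the fibers of $g|_\Sigma$ form a semi-algebraic set of dimension at most $m$ and degree at most $CB^C$. Its $m$-volume is at most $CB^C$, and the Jacobian of $g$ along it is at most $\gamma$. Passing to the $\gamma$-neighborhood of the semi-algebraic set $g(\Sigma)$ adds at most $CB^C\gamma$.

### 2.3. The $(\theta,E)$ estimates

Fix the following exponents, which depend only on the dimensions:

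$$q=\nu+2,\quad C_1=d+m+\nu+2,\quad b=20C_1,\quad\kappa=b^{-2q},\quad\tau=\kappa/5,\quad a=3\tau^{-q}.$$

A *scale* is a power of $2$. To a scale $K$ we attach

$$K'=(\log K)^a,\qquad K''=(K')^{2/\tau},\qquad\rho_K=e^{-3K'},\qquad\sigma_K=e^{-2K''},$$

where $K'$ and $K''$ are rounded up to scales.

Let $K_*$ be a large constant, so that in particular $K''\le K^{\kappa/100}$ for $K\ge K_*$. Let $K_0$ be any sufficiently large scale, with $(\log K_0)^2\ge K_*$, and assume

$$|\varepsilon|\le e^{-3K_0}.$$

We write $K^{o(1)}$ for quantities that are smaller than any fixed positive power of $K\ge K_0$ once $K_0$ is large.

Consider the following property of $\omega$.

**(C$_K$)** For every $x\in\mathcal X$ there is $R\in[K^\kappa,K/2]$ such that $(\omega,x)^{(n)}$ is $K'$-singular for at most $R^{1/10}$ sites with $|n|\le R$.

Let $\Omega_K$ be the set of $\omega\in\Omega$ satisfying (C$_L$) at all scales $K_0\le L\le K$. In particular, $\Omega_K=\Omega$ for $K<K_0$. The *admissible directions* in $x$ are $(\mathbf e,0)$, with $\mathbf e\in\mathcal E$, and the energy direction $(0,1)$.

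**Main Lemma.** *Let $K\ge K_*$ be a scale, and write $\rho=\rho_K$, $\sigma=\sigma_K$.*

(A) *Let $z_0=(\omega_0,x_0)\in\Omega_K\times\mathcal X$, let $\mathbf e$ be an admissible direction, and let $W$ be a translate of $U$. There are $R\in[K^\kappa,K]$, $t_*\in[-\rho,\rho]$ and a function $f$, holomorphic on*

$$\mathcal D=\{|\omega-\omega_0|<\sigma,\ |x-x_0|<e^{-2K'}\}$$

*and real at real points, such that*

$$|f|\le e^{R^{1/5}}\text{ on }\mathcal D,\qquad|f|\ge e^{-R^{1/5}}\text{ on }\mathcal D\cap\{|x-x_0-t_*\mathbf e|\le\sigma\}.\tag{2.3}$$

*Moreover, every real $z\in\mathcal D$ with*

$$|f(z)|\ge e^{-R^{1/2}}\tag{2.4}$$

*is $K$-regular for all members of the $K$-class of $W$.*

(B) *Let $\omega\in\Omega_K$, and let $\ell\subset\mathcal X$ be a segment of length at most $1$ with admissible direction. Then*

$$\operatorname{meas}\{x\in\ell:(\omega,x)\text{ is $K$-singular}\}\le e^{-K^\tau}.$$

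(C) *If $K\ge K_0$, then $\operatorname{meas}(\Omega_{K/2}\setminus\Omega_K)\le K^{-\kappa/20}$.*

### 2.4. Proof of the Main Lemma, parts (A) and (B)

We argue by induction on the scale. Part (C) is not used.

**• (A) implies (B) at the same scale.** Cover $\ell$ by $C/\rho$ segments of length $2\rho$ centered on $\ell$. For each segment and each $K$-class, apply Lemma 2.1 to $t\mapsto f(\omega,x_0+\rho t\mathbf e)$. The condition (2.4) fails on a set of length at most $C\rho e^{-cR^{3/10}}$. The total is at most $K^Ce^{-cK^{3\kappa/10}}\le e^{-K^\tau}$.

**• The initial scales: $K<K_0$.** Take $R=K$ and $f=V(\theta)+W(0)-E$. By (N), analyticity and compactness, there is a fixed $p$ such that $g(t)=f(x_0+t\mathbf e)$ satisfies $\max_{k\le p}|g^{(k)}(0)|\ge c$. Hence $|g(t_*)|\ge c\rho^p$ for some $|t_*|\le\rho$. Since $\sigma\ll\rho^p$ and $e^{-K^{1/5}}\ll\rho^p$, this gives (2.3).

If (2.4) holds and $\tilde W$ is in the class of $W$, then $|V(\theta)+\tilde W(0)-E|\ge e^{-K}$. The vector $h=\delta_0/(V(\theta)+\tilde W(0)-E)$ satisfies (2.2), because its error is $\varepsilon\Delta h$.

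**• The general scales: $K\ge K_0$.** Take $R$ from (C$_K$) at $z_0$, and let $\Lambda=\{|n|\le R\}$. Call $n\in\Lambda$ *bad* if $z_0^{(n)}$ is $K'$-singular, and *good* otherwise. The number of bad sites is $J\le R^{1/10}$.

One of the two segments $x_0\pm[0,\rho]\mathbf e$ lies in $\mathcal X$. Apply (B) at scale $K''$ to its translates by $(A(\omega_0)n,0)$, for $n$ bad. Since

$$Je^{-(K'')^\tau}\le Ke^{-(K')^2}<\rho,$$

there is a point $z_*=(\omega_0,x_0+t_*\mathbf e)$, $|t_*|\le\rho$, such that $z_*^{(n)}$ is $K''$-regular for every bad $n$.

For good $n$, let $h_n$ satisfy (2.2) at $z_0^{(n)}$ and scale $K'$. For bad $n$, let $h_n$ satisfy (2.2) at $z_*^{(n)}$ and scale $K''$. In both cases the background is $W(n+\cdot)$. Define

$$P\delta_n=S_nh_n\quad(n\in\Lambda),\qquad Q(z)=\chi_\Lambda T(z,W)P,$$

where $\chi_\Lambda$ is restriction to $\Lambda$. The matrix $Q$ is holomorphic on $\mathcal D$, and $P$ does not depend on $z$.

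We use the operator norm induced by $\|\cdot\|_{K''}$. It equals the maximum over $n$ of the norm of the $n$-th column divided by $\|\delta_n\|_{K''}$. Thus $\|P\|\le e^{K''}$. For $z,\tilde z\in\mathcal D$,

$$\|\chi_\Lambda(T(z,W)-T(\tilde z,W))\|\le C(|x-\tilde x|+K|\omega-\tilde\omega|).\tag{2.5}$$

Write $Q=1+G_0+G_1$, where $G_0$ consists of the good columns of $Q-1$ and $G_1$ of the bad ones. From (2.1), (2.2) and (2.5), on $\mathcal D$ we have

$$\|G_0\|\le\tfrac1{10}+Ce^{K'}(e^{-2K'}+K\sigma)\le\tfrac14,\qquad\|G_1\|\le Ce^{K''}.$$

Where $|x-x_0-t_*\mathbf e|\le\sigma$, comparison with $z_*$ gives the better bound

$$\|G_1\|\le\tfrac1{10}+Ce^{K''}K\sigma\le\tfrac14.$$

Set

$$G=(1+G_0)^{-1}G_1,\qquad f=\det(1+G).$$

The rank of $G$ is at most $J$. Hence $|f|\le(Ce^{K''})^J$ on $\mathcal D$, and $|f|\ge(2/3)^J$ where $\|G_1\|\le1/4$. Since $J\le R^{1/10}$ and $K''\le R^{1/100}$, this proves (2.3).

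Now let $z\in\mathcal D$ be real and satisfy (2.4). The range of $G$ is invariant under $1+G$, has dimension at most $J$, and the restriction of $1+G$ to it has determinant $f$. By the Cayley–Hamilton theorem, this restriction has an inverse of norm at most $(Ce^{K''})^J/|f|$. Using $(1+G)^{-1}=1-(1+G)^{-1}G$, we obtain

$$\|Q^{-1}\|\le(Ce^{K''})^{J+1}e^{R^{1/2}}.$$

Let $h=PQ^{-1}\delta_0$. It is supported in $|n|\le R+K''\le K$, and $\|h\|_{K''}\le e^{2R^{1/2}}\le e^K$. By construction, $T(z,W)h-\delta_0$ vanishes on $\Lambda$. Since $1/\log K''-1/\log K\ge1/\log K$,

$$\|T(z,W)h-\delta_0\|_K\le Ce^{2R^{1/2}-R/\log K}\le1/20.$$

Replacing $W$ by another member of its $K$-class adds at most $e^{-K+2R^{1/2}}\le1/20$. This proves (A). $\square$

### 2.5. Elimination of the starting point: proof of part (C)

We first show that a sublevel set is close to a few analytic pieces of lower dimension.

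**Lemma 2.4.** *Let $L\ge K_*$ be a scale, $R\in[L^\kappa,L]$ and $1\le\mu\le m+\nu+1$. Let $F$ be holomorphic on $\{|y_i|<10\}\subset\mathbb C^\mu$ and real at real points. Suppose that $|F|\le e^{R^{1/5}}$, and that $|F(y_*)|\ge e^{-R^{1/5}}$ for some $y_*\in[-1,1]^\mu$. Then*

$$\{y\in[-1,1]^\mu:|F(y)|\le2e^{-R^{1/2}}\}\tag{2.6}$$

*lies within distance $e^{-L^{\kappa/4}}$ of the union of at most $L^C$ sets $\varphi([-1,1]^{\mu-1})$. Each $\varphi$ is a real polynomial map of degree at most $L$ that sends $\{|s_i|\le2\}$ into $\{|y_i|\le2\}$.*

*Proof.* Put $\eta=e^{-R^{1/2}}$, and let $\tilde F$ be the Taylor polynomial of $F$ at $0$ of degree $L$. By Cauchy's estimates, $|F-\tilde F|\le\eta$ on the real cube. The set

$$\mathcal Y=\{y\in[-1,1]^\mu:\tilde F(y)^2=16\eta^2\}$$

has dimension at most $\mu-1$, since $|\tilde F(y_*)|>4\eta$.

Let $y$ belong to (2.6), and apply Lemma 2.1 to $t\mapsto F(y_*+t(y-y_*))$. It gives a point of the segment $[y_*,y]$, within $Ce^{-cR^{3/10}}$ of $y$, at which $|F|>5\eta$. There $|\tilde F|>4\eta$, while $|\tilde F(y)|\le3\eta$. So $y$ is within $Ce^{-cR^{3/10}}$ of $\mathcal Y$.

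Apply Lemma 2.2 to $\mathcal Y$ with $r=L+1$, adding dummy variables if its dimension is less than $\mu-1$. This gives at most $L^C$ maps whose components satisfy $|\partial^\alpha\varphi|\le2\alpha!$. Cut their domains into cubes of half side $1/(20\mu)$. On each cube, replace the map by its Taylor polynomial of degree $L$ at the center, and rescale the cube to $[-1,1]^{\mu-1}$.

The error in each component is at most $20^{-L}$. On $\{|s_i|\le2\}$, each component differs from its value at the center by at most $2\sum_{k\ge1}10^{-k}<1$. The lemma follows. $\square$

**Definition.** A *$\mu$-chart* is a real polynomial map $\Phi(s)=(\omega(s),x(s))$ on $\mathbb C^\mu$ that sends $\{|s_i|\le2\}$ into a complex ball of radius $c_0$ centered in $\Omega\times\mathcal X$. Distances to a chart are distances to $\Phi([-1,1]^\mu)$.

We fix $c_0$ so small that $A$ is holomorphic and bounded near these balls, and that the first two derivatives of any chart have norm at most $1$ on $\{|s_i|\le3/2\}$.

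The next lemma is the main step. Its exceptional set does not depend on the site $n$.

**Lemma 2.5.** *Let $K\ge K_0$ and $L$ be scales with $(\log K)^2\le L\le K'$. Let $K^\kappa\le M<\tilde M\le K$ and $m\le\mu\le m+\nu+1$. Suppose that $Z\subset\Omega_L\times\mathcal X$ lies within $e^{-L}$ of $\mathcal N$ $\mu$-charts of degree at most $B\le(K')^q$. Then there is $\mathcal B\subset\mathbb R^m$, with*

$$\operatorname{meas}\mathcal B\le\mathcal NM^{-1/5},$$

*such that the set*

$$\tilde Z=\{z\in Z:\ \omega\notin\mathcal B,\ z^{(n)}\text{ is $L$-singular for some }M<|n|\le\tilde M\}$$

*lies within $e^{-L^\tau}$ of at most $\mathcal N\tilde M^{C_1}$ $(\mu-1)$-charts of degree at most $BL$.*

*Proof.* Write $\rho=\rho_L$, $\sigma=\sigma_L$ and $\gamma=M^{-1/4}$. The hypotheses give

$$1/\rho\le1/\sigma=K^{o(1)},\qquad Ke^{-L}\le e^{-L/2}\ll M^{-1/2}\ll\sigma.\tag{2.7}$$

For each chart, apply Lemma 2.3 to $s\mapsto\omega(s)$, and let $\mathcal B$ be the union of the resulting neighborhoods. Its measure is at most $C\mathcal NB^C\gamma\le\mathcal NM^{-1/5}$. If $z\in\tilde Z$ is within $e^{-L}$ of $\Phi(s)$, then $d\omega(s)$ has a right inverse of norm at most $1/\gamma$.

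Fix a chart $\Phi$ and a site $n$ with $M<|n|\le\tilde M$. Let $\mathcal S$ be the set of $s\in[-1,1]^\mu$ such that $\Phi(s)$ is within $e^{-L}$ of $\tilde Z$.

*Step 1: an adapted box.* Take $s_0\in\mathcal S$, and $z_0=(\omega_0,x_0)\in\tilde Z$ within $e^{-L}$ of $\Phi(s_0)$. By (S) there is $j$ with

$$\lambda:=|\partial_{\omega_j}A(\omega_0)n|\in[c|n|,C|n|].$$

The direction $\mathbf e=(\partial_{\omega_j}A(\omega_0)n/\lambda,0)$ is admissible. Choose $\xi\in\mathbb R^\mu$ such that $d\omega(s_0)\xi$ is the $j$-th basis vector and $1\le|\xi|\le1/\gamma$. Let $\xi_2,\dots,\xi_\mu$ be an orthonormal basis of $\xi^\perp$, and define

$$\Xi(y)=s_0+\rho\Big(\frac{y_1\xi}{\lambda}+\frac1{|n|}\sum_{i\ge2}y_i\xi_i\Big).$$

The box $\Xi([-1,1]^\mu)$ contains the ball of radius $c\rho/|n|$ about $s_0$. Choosing $s_0$ in a maximal separated subset of $\mathcal S$, we cover $\mathcal S$ by at most $(C|n|/\rho)^\mu$ such boxes.

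*Step 2: the image of a box.* For complex $|y_i|<10$ we have $|\Xi(y)-s_0|\le C/(\gamma|n|)$. The first two derivatives of $s\mapsto\Phi(s)^{(n)}$ are bounded by $C|n|$. In its Taylor expansion at $s_0$, the quadratic remainder is therefore at most $C/(\gamma^2|n|)\le CM^{-1/2}$. In the linear term, the vector $\xi/\lambda$ is sent to $(0,\mathbf e)+O(M^{-1/2})$. Using (2.7) to replace $\Phi(s_0)$ by $z_0$, we get

$$\Phi(\Xi(y))^{(n)}=z_0^{(n)}+\Big(0,\ \rho y_1\mathbf e+O\Big(\rho\sum_{i\ge2}|y_i|\Big)\Big)+O(M^{-1/2}).\tag{2.8}$$

For each $L$-class, take $R$, $t_*$, $f$ and $\mathcal D$ from part (A) at scale $L$, at the point $z_0^{(n)}$ and in the direction $\mathbf e$. By (2.7) and (2.8), the points $\Phi(\Xi(y))^{(n)}$ lie in the concentric copy of $\mathcal D$ of half the size. So

$$F(y)=f\big(\Phi(\Xi(y))^{(n)}\big)$$

is holomorphic for $|y_i|<10$. By (2.3) and (2.8), it satisfies the hypotheses of Lemma 2.4 with $y_*=(t_*/\rho,0,\dots,0)$.

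*Step 3: lowering the dimension.* Let $z\in\tilde Z$ be within $e^{-L}$ of $\Phi(\Xi(y))$, with $y\in[-1,1]^\mu$, and suppose that $z^{(n)}$ is $L$-singular. Then $z^{(n)}$ is within $CKe^{-L}$ of $\Phi(\Xi(y))^{(n)}$, and $|f(z^{(n)})|<e^{-R^{1/2}}$ for one of the classes. By Cauchy's estimate and (2.7),

$$|F(y)-f(z^{(n)})|\le Ce^{R^{1/5}}\sigma^{-1}Ke^{-L}\le e^{-R^{1/2}}.$$

Thus $y$ belongs to (2.6). By Lemma 2.4, $z$ is within

$$e^{-L}+Ce^{-L^{\kappa/4}}\le e^{-L^\tau}$$

of one of the maps $\Phi\circ\Xi\circ\varphi$. These are $(\mu-1)$-charts of degree at most $BL$. Counting the charts $\Phi$, the sites, the boxes, the classes and the maps $\varphi$, their number is at most

$$\mathcal N(3\tilde M)^d(C\tilde M/\rho)^\mu L^C\le\mathcal N\tilde M^{C_1}.\qquad\square$$

We also use an elementary fact. Since charts are Lipschitz, the $\eta$-neighborhood of an $(m-1)$-chart, $\eta<1$, satisfies

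$$\operatorname{meas}(\text{its projection to the $\omega$ variable})\le C\eta.\tag{2.9}$$

*Proof of (C).* Put $R_l=K^{\kappa b^l}$ for $0\le l\le2q-1$. Let $L_1=K'$, and let $L_{j+1}$ be the largest scale not exceeding $L_j^\tau$. By the choice of $a$, $L_{q+1}\ge(\log K)^2$.

The set $Z_0=\Omega_{K/2}\times[0,1]^\nu\times I$ is covered by $C$ affine charts of dimension $m+\nu+1$. For $j=1,\dots,q$, apply Lemma 2.5 to $Z_{j-1}$ with

$$L=L_j,\qquad M=R_{2j-2},\qquad\tilde M=R_{2j-1}.$$

Denote the resulting sets by $\mathcal B_j$ and $Z_j$. Inductively, $Z_j$ lies within $e^{-L_{j+1}}$ of at most $R_{2j-1}^{2C_1}=R_{2j}^{1/10}$ charts of dimension $m+\nu+1-j$, where $R_{2q}=K$. Consequently

$$\operatorname{meas}\mathcal B_j\le R_{2j-2}^{1/10-1/5}\le K^{-\kappa/10}.$$

The last charts have dimension $m-1$. By (2.9), the projection of $Z_q$ has measure at most $CKe^{-(\log K)^2}$.

Suppose that (C$_K$) fails for some $\omega\in\Omega_{K/2}$ and $x\in\mathcal X$. By periodicity we may assume $(\omega,x)\in Z_0$. Since $(2R_{2j-2}+1)^d\le R_{2j-1}^{1/10}$, each shell $R_{2j-2}<|n|\le R_{2j-1}$ contains a $K'$-singular site. This site is also $L_j$-singular. Hence $\omega\in\bigcup_j\mathcal B_j$, or $(\omega,x)\in Z_q$. The measure of such $\omega$ is at most

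$$qK^{-\kappa/10}+CKe^{-(\log K)^2}\le K^{-\kappa/20}.\qquad\square$$

## 3. Spectral analysis – proof of the Theorem

Let $\Omega_\infty=\bigcap_K\Omega_K$. By part (C), summed over the scales $K\ge K_0$,

$$\operatorname{meas}(\Omega\setminus\Omega_\infty)\le CK_0^{-\kappa/20}.$$

Choose $K_0$ so that this is less than $\delta$, and set $\varepsilon_0=e^{-3K_0}$. Let $\Omega'\subset\Omega_\infty$ be a measurable set with $\operatorname{meas}(\Omega\setminus\Omega')\le\delta$. From now on $\theta$ is fixed, and $z=(\omega,\theta,E)$.

### 3.1. Elimination of the energy

**Lemma 3.1.** *For almost every $\omega\in\Omega'$ the following holds. Suppose that $E\in I$ and that, for some $n_0$, the point $z^{(n_0)}$ is singular at every scale. Then for all but finitely many $n$, the point $z^{(n)}$ is regular at some scale.*

*Proof.* Fix $n_0$, and a scale $K$ which is large in terms of $n_0$. Write $\rho=\rho_{K'}$ and $\sigma=\sigma_{K'}$, and let

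$$Z=\{z:\ \omega\in\Omega',\ E\in I,\ z^{(n_0)}\text{ is $K'$-singular}\}.$$

Cover $Z$ by $C\sigma^{-2m}\rho^{-1}=K^{o(1)}$ boxes centered at points $z_0\in Z$, of the form

$$z(y)=\big(\omega_0+\sigma^2(y_1,\dots,y_m),\ \theta,\ E_0+\rho y_{m+1}\big),\qquad y\in[-1,1]^{m+1}.$$

For each box and each $K'$-class, apply part (A) at scale $K'$, at the point $z_0^{(n_0)}$ and in the energy direction. The function $F(y)=f(z(y)^{(n_0)})$ satisfies the hypotheses of Lemma 2.4, with $y_*=(0,\dots,0,t_*/\rho)$. Every point of $Z$ in the box belongs to (2.6) for one of the classes.

Let $L$ be the largest scale not exceeding $(K')^\tau$. Then $L^\tau\ge(\log K)^2$, and by Lemma 2.4 the set $Z$ lies within $e^{-L}$ of $K^{o(1)}$ $m$-charts of degree at most $K'$.

Apply Lemma 2.5 with $M=K^{1/2}$ and $\tilde M=K$, followed by (2.9). We obtain a set of frequencies of measure at most

$$K^{o(1)-1/10}+CK^{C_1+1}e^{-(\log K)^2}\le K^{-1/20},$$

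outside of which, for every $E\in I$,

$$z^{(n_0)}\text{ is $K'$-singular}\ \Longrightarrow\ z^{(n)}\text{ is $L$-regular for all }K^{1/2}<|n|\le K.\tag{3.1}$$

These measures are summable over the scales. By the Borel–Cantelli lemma, for almost every $\omega\in\Omega'$ and every $n_0$, (3.1) holds at all large scales. The shells in (3.1) cover all but finitely many sites. $\square$

### 3.2. Decay of the eigenfunctions

*Proof of the Theorem.* Fix $\omega$ as in Lemma 3.1. Let $E\in I$, and let $\psi\ne0$ be a polynomially bounded solution of $H\psi=E\psi$. Define

$$\Psi(n)=\max_k e^{-|k-n|}|\psi(k)|>0.$$

Suppose that $z^{(n)}$ is regular at some scale, and take $h$ from (2.2) with $W=U(n+\cdot)$. Since $h$ has finite support, $\langle\psi,(H-E)S_nh\rangle=0$. By (2.1),

$$|\psi(n)|=\big|\big\langle\psi,S_n\big(\delta_0-T(z^{(n)},W)h\big)\big\rangle\big|\le\tfrac1{10}\Psi(n).\tag{3.2}$$

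Call $k$ a *peak* if $|\psi(k)|=\Psi(k)$. By (3.2), a peak is singular at every scale. By the triangle inequality, any $k$ that attains the maximum defining $\Psi(n)$ is a peak. So a peak $n_0$ exists, and Lemma 3.1 shows that there are only finitely many peaks. Therefore

$$|\psi(n)|\le\Psi(n)=\max_{k\text{ a peak}}e^{-|k-n|}|\psi(k)|\le C_\psi e^{-|n|}.$$

By the Shnol–Berezanskii theorem [K, sect. 7], the spectral measures of $H$ are carried by the energies that admit a non-zero polynomially bounded solution. We have shown that those in $I$ are eigenvalues, so the spectrum in $I$ is pure point. The decay estimate applies to every eigenfunction with eigenvalue in $I$. $\square$

### 3.3. Proof of the Corollaries

For (1.1), take $m=D$, $\nu=N$, $d=ND$, and

$$A(\omega)n=(\omega\cdot n_1,\dots,\omega\cdot n_N),\qquad V(\theta)=\sum_iv(\theta_i).$$

The vector $\partial_{\omega_j}A(\omega)n$ lists the $j$-th coordinates of the particles, so (S) holds. For (U), classify the translates by recording which differences $n_i-n_j$ have size at most $2L+CL^{1/\alpha}$, together with their values. There are polynomially many such records, and the other pairs contribute at most $e^{-L}/2$ on $[-L,L]^d$.

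It remains to check (N). Suppose that

$$\sum_iv(\theta_i+te_i)\equiv E_0,\qquad(e_1,\dots,e_N)\ne0,\tag{3.3}$$

and let $\mathcal J=\{i:e_i\ne0\}$. Averaging in $t$ gives

$$E_0=|\mathcal J|\,\bar v+\sum_{i\notin\mathcal J}v(\theta_i),\qquad\sum_{i\in\mathcal J}\big(v(\theta_i+te_i)-\bar v\big)\equiv0.\tag{3.4}$$

Since $v$ is not constant, $|\mathcal J|\ge2$. The first identity then proves Corollary 1 (ii).

If (1.3) holds, choose $t$ at which one term of the last sum in (3.4) is maximal. The sum is then positive, so (3.3) is impossible.

To construct $P_N$, rescale $t$ so that the smallest non-zero $|e_i|$ is $1$ and some $e_i$ equals $1$. Put $\zeta_i=e^{2\pi\sqrt{-1}\,\theta_i}$ and $k_0=N(N+1)$. For $1\le k\le k_0$, the Fourier coefficient of (3.3) at frequency $k$ vanishes. This reads

$$\Big(\sum_{e_i=1}\zeta_i^k\Big)\hat v(k)+\Big(\sum_{e_i=-1}\zeta_i^{-k}\Big)\overline{\hat v(k)}+\mathcal L_k=0,\tag{3.5}$$

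where $\mathcal L_k$ comes from the terms with $|e_i|>1$ and is real-linear in $\hat v(1),\dots,\hat v(k-1)$.

By the Vandermonde determinant, the first sum in (3.5) cannot vanish for $N$ consecutive values of $k$. For fixed $(e_i)$ and $\zeta$, the triangular system (3.5) thus has real rank at least $N+1$.

A number $e_i$ enters (3.5) only if $e_i=k/k'$ with $1\le|k'|\le k\le k_0$. So only finitely many systems arise, each polynomial in $(\zeta,\bar\zeta)$, and $\zeta$ ranges over an $N$-dimensional torus. Hence the vectors $(\hat v(1),\dots,\hat v(k_0))$ for which (3.3) can occur lie in a semi-algebraic set of positive codimension. Let $P_N$ be a non-zero polynomial vanishing on this set.

Under either hypothesis of (i), $V$ is therefore non-constant on every line, and (N) holds for every $I$. Taking $I$ to contain the spectrum for all $|\varepsilon|\le1$ completes the proof of Corollary 1.

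In Corollary 2, $\partial_\omega A(\omega)$ is a rotation, so (S) holds. Condition (U) is trivial and (N) is the hypothesis. For the sum of two cosines, (3.4) with $N=2$ gives $E_0=0$. $\square$
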